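\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\M}{\hat M}
\newcommand{\T}{\hat T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\Hs}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title{Mixing rates of semi-dispersing billiards in rational polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the rate of mixing of the billiard in an arbitrary rational polygon with smooth, strictly convex scatterers. Previous results concern rectangles. The map induced on the scatterers always mixes exponentially. The full billiard map mixes exponentially if the horizon is finite, and at the rate $n^{-1+o(1)}$ otherwise. More precisely, correlations are bounded, with no logarithmic loss, in terms of the measure of the directions that admit a long free flight. Applications include tables with isolated corridors, where the exact order is $1/n$, and an L-shaped table, where it is $(\log n)/n$.
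\end{abstract}

\section{Introduction}

This paper is about decay of correlations in semi-dispersing billiards, in which a particle moves in a polygon with finitely many convex scatterers. The scatterers make the dynamics hyperbolic, while the flat sides allow long stretches of regular motion. We find the rate of mixing for every polygon whose angles are rational multiples of $\pi$, and every configuration of smooth scatterers.

We begin with the earlier results closest to ours. For dispersing billiards on the torus, exponential mixing is due to Young \cite{Y} for finite horizon and to Chernov \cite{C} for infinite horizon. Extending a method of Markarian \cite{Ma}, Chernov and Zhang \cite{CZ05} studied a rectangle with scatterers by inducing on the scatterers. They obtained the bound $(\log n)^2/n$, and removed the logarithm in \cite{CZ08}. Bruin, Melbourne and Terhesiu \cite{BMT} showed that $1/n$ is the exact order, and the upper bound for the flow is in \cite{BBM}. In all these works on semi-dispersing tables, and in the recent \cite{BS}, the polygon is a rectangle. Its reflections tile the plane, so the induced map is a periodic Lorentz gas with finitely many corridors. We are not aware of any mixing rate, even for the induced map, when the polygon does not tile the plane by reflections.

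A general rational polygon unfolds to a surface with cone points, and two difficulties appear. The orbits that avoid the scatterers may fill infinitely many corridors, or a subsurface on which the flow is minimal. Also, the vertices can split a beam, during one long flight, into many pieces that are no wider than the original beam. The one-step expansion estimate of \cite{CZ05} is then unavailable. Brown and N\'andori \cite{BN} met the second difficulty in dispersing billiards with corners, and overcame it for finitely many corridors under non-degeneracy assumptions.

Our goal is to \textit{determine the rate of mixing with no assumption on the corridors or on the singularities}. The answer is Theorem~\ref{main}. We add some comments on the results and on the origin of the methods.

\textit{Growth of unstable curves.} We do not describe the long flights one by one. A long flight forces the Teichm\"uller geodesic in its direction to stay in the thin part of moduli space, apart from boundedly many time windows. In the spirit of \cite{KMS}, we bound the measure of such directions using the results of Minsky--Weiss \cite{MW}, Eskin--Masur \cite{EM} and Athreya \cite{At}. This leads to a growth lemma with a small exponent, of the type introduced in \cite{CZ09}. Repeated cuts are controlled by a quadrant argument related to that of De Simoi and T\'oth \cite{DT}.

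\textit{Logarithmic factors.} The passage from the free flights to the correlations loses no logarithm (Theorem~\ref{sharp}). Here we follow Chernov--Zhang \cite{CZ08} and B\'alint--Kom\'alovics \cite{BK}: we single out the longest flight, and use the growth lemma to show that few neighbouring flights are comparable to it. Logarithms can nevertheless come from the geometry, and the bound $O(1/n)$ is false already for an L-shaped table. Similar logarithms occur in the count of saddle connections that avoid a slit \cite{AMPS}.

\textit{Lower bounds.} We use the standard pairs and the magnet of Chernov and Dolgopyat \cite[Chapter~7]{CM} to derive a scalar renewal equation. It gives upper and lower bounds together, in the form familiar from \cite{BMT}. No Young tower is needed.

Section~\ref{setting} describes the setting and the known results that we use. The theorems are stated and proved in Section~\ref{results}. Section~\ref{examples} contains a corollary and an example with exact rates. The Appendix has two geometric lemmas and the proof of weak mixing.

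We write $a\ll b$ for $|a|\le Cb$, and $a\asymp b$ for $a\ll b\ll a$. The constants $C,c>0$ and $\vartheta\in(0,1)$ may change from line to line. Length and Lebesgue measure are denoted by $|\cdot|$.

\section{Setting}\label{setting}

\textbf{The table.} Let $P$ be a polygon, not necessarily convex, with angles in $\pi\mathbb Q$. The \emph{scatterers} are a finite nonempty collection of disjoint closed convex sets in the interior of $P$, with $C^3$ boundaries of positive curvature. The collision space $M$ has one component for each side and each scatterer, with the usual coordinates $(r,\varphi)$. The billiard map $T$ preserves the probability measure $d\mu=c\cos\varphi\,dr\,d\varphi$.

Let $\M\subset M$ consist of the collisions with scatterers, and let $\T=T^R$ be the first return map. For $x\in\M$ put $x_i=\T^ix$. The trajectory from $x$ to $x_1$ is the \emph{flight} of $x$. Its length $\tau(x)$ is bounded below, and $R\asymp\tau$.

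\medskip\noindent\textbf{Unfolding.} Finitely many reflected copies of $P$ form a translation surface $X$, on which flights are straight segments. All but countably many directions on $X$ are minimal \cite{ZK}. Let $\Sigma$ be the set of copies of the vertices. For a direction $\theta$, let $\Sigma_\theta$ be $\Sigma$ together with the points where the copies of the scatterers are tangent to $\theta$. The lifts of the vertices and of the scatterers to the universal cover of $X$ are the \emph{obstacles}. They are uniformly separated. A flight is \emph{singular} if it meets a vertex or is tangent to a scatterer, and \emph{regular} otherwise.

In a given direction only boundedly many flights are singular, since each is found by going backwards from a point of $\Sigma_\theta$. By Poincar\'e recurrence, as for interval exchanges, the other flights form a bounded number of \emph{strips}, each running from a scatterer to a scatterer. The strips are disjoint, so a strip of length $t$ has width $O(1/t)$. Up to a constant, $\mu$ is the product of $d\theta$ and the width.

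\medskip\noindent\textbf{Hyperbolicity.} Along a regular flight, $D\T$ is given, up to sign, by the same formula as for a dispersing billiard. The following standard facts are therefore available \cite[Chapters 4 and 5]{CM}. Each has a time-reversed version for stable curves.

\smallskip\noindent\textbf{(H1)} A curve is \emph{increasing} if $r$ and $\varphi$ are both nondecreasing along it. Such a curve emits a diverging beam, and its image is increasing. \emph{Unstable curves} form an invariant closed class of increasing curves, with bounded curvature and with slopes between two positive constants. The class contains the straight segments with such slopes in the unstable cone, and the curves of constant incoming direction. There is $\Lambda>1$ such that $D\T^n$ expands unstable vectors by at least $c\Lambda^n$; it also contracts the angles between them exponentially. Along an unstable curve the direction of the flight changes at speed $\asymp1$, and at distance $s\ge c$ the ray moves sideways at speed $\asymp s$.

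\smallskip\noindent\textbf{(H2)} Fix a large $k_0$ and put $\kappa=k_0^{-2}$. Let $\partial\Hs$ be the union of $\partial\M$ and the lines $|\varphi|=\pi/2-k^{-2}$, $k\ge k_0$. It divides $\M$ into homogeneity strips; $\Hs_0$ is the union of the central ones. An \emph{H-curve} is an unstable curve disjoint from $\partial\Hs$. Let $\mathcal D_n$ be the set of $x$ whose first $n$ flights are regular and for which $x_0,\dots,x_n\notin\partial\Hs$. The \emph{$n$-cells} of an H-curve $W$ are the components of $W\cap\mathcal D_n$.

A \emph{standard pair} is an H-curve with a probability measure. The measure is obtained from arclength or from $\cos\varphi\,dr$ on some H-curve, by conditioning on an arc of an $n$-cell and applying $\T^n$. On an arc $V$, the logarithm of its density oscillates by at most $C|V|^{1/3}$. For $|V|\le\kappa^{3/2}$, this $C$ does not depend on $k_0$.

\smallskip\noindent\textbf{(H3)} A \emph{stable H-manifold} is a stable curve contained in every $\mathcal D_n$. The holonomy along stable H-manifolds between nearby H-curves is absolutely continuous. The logarithm of its Jacobian is bounded, and oscillates by $O(\vartheta^n)$ on an $n$-cell.

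\smallskip
Given a standard pair $(W,\PP)$, let $V_n$ be the image under $\T^n$ of the $n$-cell of $x$. Put $L_n=|V_n|$, and let $d_n$ be the distance from $x_n$ to the endpoints of $V_n$. Let $d^s(x)$ and $d^u(x)$ be the distances from $x$ to the endpoints of its maximal stable and unstable H-manifolds.

The \emph{clearance} $\chi(x)$ is the smallest of three numbers: $d(x,\partial\Hs)$, $d(x_1,\partial\Hs)$, and the distance from the flight of $x$ to the obstacles other than the two that it joins. A diverging beam is widest at its end. So an unstable curve through $x$ is not cut before its image extends to distance $c\chi(x)$ from $x_1$. Therefore, for $J\le n$,
\begin{equation}\label{size}
d_n\ge c\min\Big\{\Lambda^Jd_{n-J},\ \min_{1\le j\le J}\Lambda^j\chi(x_{n-j})\Big\},
\qquad d^s(x)\ge c\inf_{j\ge0}\Lambda^j\chi(x_j).
\end{equation}
The second bound follows from the time reversal of the first, by pulling back stable curves and passing to the limit.

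\medskip\noindent\textbf{Translation surfaces.} Let $g_t=\mathrm{diag}(e^t,e^{-t})$, let $u_s$ be the upper triangular unipotent matrix with entry $s$, and let $k_\theta$ be the rotation. The \emph{systole} of a surface is the length of its shortest saddle connection. It is bounded in terms of the area. We use two results.

\smallskip\noindent\textbf{(F1)} \cite[Theorem 6.3]{MW} For a given area, genus and number of singular or marked points, there are $C,\alpha,\rho_0>0$ with the following property. Let $\rho\le\rho_0$ and let $I$ be an interval. Suppose that each saddle connection of $Y$ has length at least $\rho$ on $u_sY$ for some $s\in I$. Then the set of $s\in I$ for which $u_sY$ has systole below $\eps$ has measure at most $C(\eps/\rho)^\alpha|I|$.

\smallskip\noindent\textbf{(F2)} \cite[Lemma 7.5]{EM}, \cite[Section 2.3]{At} Fix a component of a stratum in genus at least two, and $\eps>0$. There is $C$ such that for every large $a$ there are $b$ and a function $\mathcal V\ge1$ on it, tending to infinity as the systole tends to $0$, with
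\[
\int\mathcal V(g_ak_\theta Y)\,d\theta\le Ce^{-(1-\eps)a}\mathcal V(Y)+b,\qquad
\mathcal V(gY)\le C\mathcal V(Y)\ \text{ for }g\in SL_2(\mathbb R),\ \|g\|\le2 .
\]

\section{The main result}\label{results}

\subsection{Definitions}

A segment on $X$ is \emph{free} if it meets neither $\Sigma$ nor a scatterer. Let $\Theta_t$ be the set of directions of the free segments of length $t$. The \emph{horizon} is finite if $\tau$ is bounded, and infinite otherwise. Let $\cN(n)$ be the number of $k\in[0,n]$ with $T^kx\in\M$. The survival probability and the correlation function are
\[
S(n)=\mu(\cN(n)=0),\qquad C_n(f,g)=\int f\cdot g\circ T^n\,d\mu-\mu(f)\mu(g).
\]

Let $F_\theta\subset X$ be the complement of the closure of the union of the scatterers and of the strips in direction $\theta$. It is open and invariant under the flow in direction $\theta$. Its boundary consists of finitely many segments in that direction. We say that \emph{the corridors are isolated} if, for every $\theta$, each component of the interior of $\overline{F_\theta}$ is a flat cylinder. This is always the case when $X$ is a torus.

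\subsection{Statement of the main result}

\begin{theorem}\label{main}
Consider any rational polygon with scatterers as in Section~\ref{setting}.
\begin{itemize}
\item[(a)] The map $\T$ has exponential decay of correlations for H\"older observables.
\item[(b)] If the horizon is finite, so does $T$.
\item[(c)] If the horizon is infinite, then $|C_n(f,g)|\ll n^{-1+\eps}$ for all H\"older $f,g$ on $M$ and all $\eps>0$. If moreover $f,g$ are supported in $\M$ and $\mu(f)\mu(g)>0$, then $C_n(f,g)\gg n^{-1}$ for large $n$.
\end{itemize}
\end{theorem}

Part (c) follows from Proposition~\ref{flat} below and the next theorem.

\begin{theorem}\label{sharp}
Suppose that the horizon is infinite and that $|\Theta_t|\ll\omega(t)$, where $\omega$ is regularly varying with negative index.
\begin{itemize}
\item[(a)] For all H\"older $f,g$ on $M$ we have $|C_n(f,g)|\ll\omega(n)$.
\item[(b)] There is a sequence $s_n$ with $S(n)\le s_n\ll\omega(n)$ such that, for all $\eps>0$ and all H\"older $f,g$ supported in $\M$,
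\[
C_n(f,g)=s_n\,\mu(f)\mu(g)+O(n^{-2+\eps}).
\]
\end{itemize}
\end{theorem}

\subsection{Some properties of free segments}

Rotate $X$ so that $\theta$ is vertical, and apply $\mathrm{diag}(v,1/v)$. Let $\ell_\theta(v)$ be the systole of the resulting surface with $\Sigma$ marked, and let $\ell^*_\theta(v)\le\ell_\theta(v)$ be its systole with $\Sigma_\theta$ marked.

\begin{lemma}\label{chain}
For $t\ge1$ and $\theta\in\Theta_t$ there is a set $Y\subset(0,\infty)$ of bounded cardinality such that
\[
\ell_\theta(v)\ll\max_{y\in Y}\min\{y/v,\ v/y\}\qquad\text{for all }1\le v\le t .
\]
In genus at least two, the same holds if only the cone points are marked.
\end{lemma}

\begin{proof}
Let $\theta$ be vertical, and let $J$ be a horizontal segment of fixed length inside a scatterer. Consider the vertical flow on $X$, ignoring the scatterers. The first return to $J$ gives boundedly many disjoint rectangles, with base and top on $J$. Let $Y$ consist of their heights, $1$ and $t$. Let $\lambda$ be the maximum in the statement; we may assume that it is small.

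Apply $\mathrm{diag}(v,1/v)$. Now $J$ and the free segment have length $\gg1/\lambda$. Each rectangle is either \emph{low}, of height at most $\lambda$, or has height at least $1/\lambda$ and hence width $O(\lambda)$. Let $U$ be the union of the closed low rectangles. Its boundary lies in the graph $\mathcal G$ formed by the vertical sides of the low rectangles and the horizontal sides of the others. This graph has length $O(\lambda)$.

Some low rectangle has width $\gg1/\lambda$, so $U\setminus\mathcal G$ contains a long horizontal segment. Every point of $U$ reaches $J$ or $\Sigma$ within vertical distance $\lambda$. So the free segment, shortened by $\lambda$ at both ends, is disjoint from $U\cup\mathcal G$. Thus two different components of the complement of $\mathcal G$ contain segments of length $\gg1/\lambda$.

Suppose that the systole exceeds $C\lambda$, with $C$ large. Then each component of $\mathcal G$ lies in an embedded Euclidean or conical disc of radius $O(\lambda)$. With their holes filled in, these components are non-separating sets, and any two are nested or disjoint. So all components of the complement of $\mathcal G$, except one, lie in such discs. These discs contain no long segment, a contradiction.
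\end{proof}

\begin{lemma}\label{nondiv}
If $v\ge1$ and $I$ is an interval of directions with $|I|\ge1/v$, then
\[
|\{\theta\in I:\ell^*_\theta(v)<\eps\}|\ll(\eps+1/v)^\alpha|I| .
\]
\end{lemma}

\begin{proof}
We may assume that $v$ is large and that $|I|\asymp1/v$. Rotate so that the centre $\theta_0$ of $I$ is vertical. As $\theta$ varies in $I$, the tangency points move by $O(v^{-1})$ vertically and $O(v^{-2})$ horizontally. After rescaling, they move by $O(1/v)$. Before rescaling, the marked points are uniformly separated. Hence $\ell^*_\theta(v)<\eps$ implies that $g_{\log v}u_sX$, with the fixed set $\Sigma_{\theta_0}$ marked and $s=\pm\tan(\theta-\theta_0)$, has systole $O(\eps+1/v)$.

A saddle connection with holonomy $(w_1,w_2)$ has length at least $v|w_1+sw_2|$ on this surface. The maximum of this quantity over our interval is $\gg|w_1|+|w_2|\gg1$. Since $g_{\log v}u_s=u_{v^2s}g_{\log v}$, we can apply (F1) with a fixed $\rho$.
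\end{proof}

\begin{proposition}\label{flat}
There is $\eta>0$ such that the following hold.
\begin{itemize}
\item[(a)] $|\Theta_t\cap I|\ll(t|I|)^{-\eta}|I|$ for every interval $I$.
\item[(b)] If the horizon is infinite, then $|\Theta_t|\gg1/t$ and $S(n)\gg1/n$.
\item[(c)] If the corridors are isolated, then $|\Theta_t|\ll1/t$.
\item[(d)] In all cases, $|\Theta_t|\ll t^{-1+\eps}$ for every $\eps>0$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $\delta=|I|$, with $t\delta$ large. By Lemma~\ref{chain} and the pigeonhole principle, for each $\theta\in\Theta_t$ there is a dyadic $v\in[(t/\delta)^{1/2},t]$ with $\ell_\theta(v)\ll(t\delta)^{-c}$. Apply Lemma~\ref{nondiv} to each of the $O(\log(t\delta))$ values of $v$.

(b), (c) Fix $\theta_0$, and consider a free segment whose direction $\theta\ne\theta_0$ is close to $\theta_0$. Suppose that one of its points lies inside a strip of direction $\theta_0$. In one of the two time directions the segment moves towards the middle line of the strip, and so stays in the strip until it reaches a scatterer. Hence the segment lies in $\overline{F_{\theta_0}}$, except for end pieces of bounded length.

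If the corridors are isolated, its length is therefore $O(1/|\theta-\theta_0|)$. Compactness of the circle of directions gives (c). In the same way, the horizon is finite if every $F_{\theta_0}$ is empty. If $F_{\theta_0}\neq\emptyset$, the area that leaves it during time $t$, under the flow in direction $\theta$, is $O(t|\theta-\theta_0|)$. For $|\theta-\theta_0|<c/t$, half of $F_{\theta_0}$ thus stays free for time $t$. The time between consecutive collisions is bounded, so (b) follows.

(d) By (c) we may assume that the genus is at least two. We iterate (F2), as in \cite{At,AS}. Take $a$ large with $e^{2a}\in\mathbb N$. It suffices to treat the directions parametrized by $u_sX$, $|s|\le1$, for finitely many rotations of $X$. Let $\mathcal F_k$ be the partition of $[-1,1]$ into intervals of length $2e^{-2ka}$. Let $\mathcal V_k$ be the supremum of $\mathcal V(g_{ka}u_sX)$ over the element of $\mathcal F_k$ that contains $s$. The matrices $g_au_s$ and $g_ak_{\pm\arctan s}$ differ by a bounded left factor, so (F2) gives
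\[
\EE(\mathcal V_{k+1}\mid\mathcal F_k)\le Ce^{-(1-\eps)a}\mathcal V_k+Cb .
\]
The right side is at most $e^{-(1-2\eps)a}\mathcal V_k$ when $\mathcal V_k\ge be^a$, and at most $C_a\mathcal V_k$ always. Let $t=e^{na}$. By Lemma~\ref{chain}, a direction in $\Theta_t$ has $\mathcal V_k\ge be^a$ for all but $K$ indices $k<n$, with $K$ independent of $n$. Fix these exceptional indices, iterate the inequality, and use $\mathcal V_n\ge1$. Summing over the choices of indices gives $|\Theta_t|\ll n^Ke^{-(1-2\eps)an}$.
\end{proof}

The strips that contain a flight longer than $t$ have width $O(1/t)$. Hence
\begin{equation}\label{tail}
\mu(x\in\M:\tau>t)\ll|\Theta_t|/t\ll t^{-\beta}\qquad\text{for every }\beta<2 .
\end{equation}

\subsection{The growth lemma}

We first bound the loss of length in a single step.

\begin{proposition}\label{onestep}
Let $W$ be an H-curve of length $\delta$, with normalized arclength $\PP$. After decreasing $\eta$, the following hold with constants independent of $k_0$:
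\begin{itemize}
\item[(a)] $\PP(\tau>t)\ll(t\delta)^{-\eta}$;
\item[(b)] $\PP(\chi<\rho\delta)+\PP(L_1<\rho\delta)\ll\rho^\eta$;
\item[(c)] $\PP(\cos\varphi(x_1)<2\kappa,\ L_1<A\delta)\ll(A\sqrt\kappa)^\eta$.
\end{itemize}
\end{proposition}

\begin{proof}
Parametrize $W$ by the direction $\theta\in I$ of the flight, so that $|I|\asymp\delta$. Part (a) is Proposition~\ref{flat}(a). For small $\rho$, put $t=\rho^{-1/8}/\delta$ and $v=\rho^{-1/4}/\delta$.

\emph{Close passages.} Prolong the rays through the scatterers. Let $B$ be the set of $\theta$ whose ray passes, before time $2t$, within $C\rho^{1/2}\delta$ of two different lifts of points of $\Sigma_\theta$. For such $\theta$ we have $\ell^*_\theta(v)\ll\rho^{1/8}$. So $|B|\ll\rho^{\alpha/8}\delta$ by Lemma~\ref{nondiv}.

Let $E$ be the set of $\theta\notin B$ whose ray passes within $\rho\delta$ of such a point $p$ at a time $s\in[c,t]$. Let $I_\theta$ be the interval of radius $\rho^{1/2}\delta/s$ about $\theta$. If $\theta'\in E\cap5I_\theta$, then the ray of $\theta'$ passes within $C\rho^{1/2}\delta$ of $p$; here a tangency point $p$ is moved along its scatterer as the direction changes. Since $\theta'\notin B$, this is the close passage of $\theta'$. By (H1), the signed distance from the ray to this point has derivative of size $\asymp s$. Hence $|E\cap5I_\theta|\ll\rho\delta/s\ll\rho^{1/2}|I_\theta|$. The Vitali covering lemma gives $|E|\ll\rho^{1/2}\delta$.

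\emph{Widths.} Discard $B\cup E$, the points with $\tau>t/2$, and the points within $\rho\delta$ of the endpoints of $W$. Their total probability is $O(\rho^\eta)$. The flight of a remaining point $x$ stays $c\rho\delta$ away from the other obstacles, and its line stays that far from the tangency points of the target. Let $W'$ be the maximal arc around $x$ on which the flights are regular, and let $w=\int_{\T W'}\cos\varphi\,dr$ be the width of its beam on arrival. Then $w\gg\rho\delta$. Thus
\begin{equation}\label{width}
\PP(w<\rho\delta)\ll\rho^\eta .
\end{equation}

\emph{Homogeneity strips.} Width on $\T W'$ has density $\asymp\tau$ with respect to arclength on $W'$, and $\tau$ varies by a bounded amount on $W'$. The curve $\T W'$ meets each homogeneity strip in at most one arc, and $\cos\varphi\ll k^{-2}$ in the $k$-th strip. So its points within $\rho\delta$ of $\partial\Hs$ have total width $O(\rho\delta)$. Its points with $\cos\varphi<2\kappa$ that lie in arcs shorter than $A\delta$ have total width $O(A\delta\sqrt\kappa)$. Now use \eqref{width} with $\rho^{1/2}$, respectively $(A\sqrt\kappa)^{1/2}$, in place of $\rho$. Finally, $x$ itself is within $\rho\delta$ of $\partial\Hs$ with probability $O(\rho)$. This proves (c) and the bound on $\chi$. The bound on $L_1$ follows from \eqref{size}.
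\end{proof}

The next lemma shows that such a loss is not repeated. It says that, away from grazing collisions, only the two outermost pieces of a short curve can be cut again. The proof is in Appendix~\ref{A1}.

\begin{lemma}\label{outer}
Given $N$ and $\kappa$, the following holds for every sufficiently short unstable curve $W$. Let $x\in W$ and $k\le N$. Suppose that the first $k$ flights of $x$ are regular, that $\cos\varphi(x_i)\ge\kappa$ for $0\le i\le k$, and that the flight of $x_k$ is singular. Then the first $k$ flights are regular on an arc of $W$ joining $x$ to an endpoint.
\end{lemma}

\begin{proposition}[Growth lemma]\label{growth}
For every sufficiently large $k_0$ there are $q\in(0,\eta]$ and $\delta_1>0$ such that every standard pair satisfies
\[
\EE L_n^{-q}\ll\vartheta^n|W|^{-q}+1,\qquad
\PP(L_i<\delta_1\text{ for all }i\le n)\ll\vartheta^n|W|^{-q}.
\]
\end{proposition}

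\begin{proof}
Let $\bar L_k=\min\{L_k,\kappa^{3/2}\}$. Cut $V_k$ into arcs of length $\asymp\bar L_k$, and apply (H2) and Proposition~\ref{onestep}(b). With a constant independent of $k_0$, this gives
\begin{equation}\label{loss}
\PP(\bar L_{k+1}<\rho\bar L_k\mid V_k)\ll\rho^\eta .
\end{equation}
Take $N$ large and put $A=\Lambda^NN^{2N/\eta}$. Then take $\kappa$ small, and finally $\delta=|W|$ small. Outside an event of probability $O(1/N)$, the following hold:
\begin{enumerate}
\item $\bar L_{k+1}\ge N^{-2/\eta}\bar L_k$ for $0\le k<N$;
\item if $L_1<A\delta$, then $d_1\ge L_1/N$;
\item if $1\le k\le N$ and $L_{k-1},L_k<A\delta$, then $\cos\varphi(x_k)\ge2\kappa$.
\end{enumerate}
Indeed, (1) follows from \eqref{loss} and (2) from (H2). Property (1) gives $L_{k-1}\ge\delta/A$. So by Proposition~\ref{onestep}(c), (3) fails while (1) holds with probability $O(N(A^2\sqrt\kappa)^\eta)$.

We claim that (1)--(3) imply $\bar L_N\ge\Lambda^{N/2}\delta$. If $L_k\ge A\delta$ for some $k\le N$, this follows from (1). Otherwise, by (3), the curves $V_1,\dots,V_N$ lie in $\{\cos\varphi>\kappa\}$ and their closures miss $\partial\Hs$. So they are cut by singular flights only. Let $m\le N$ be the last time at which an endpoint of $V_m$ is the image of an endpoint of $V_1$. Then $L_m\ge c\Lambda^md_1$. By Lemma~\ref{outer}, applied to $V_1$, no point of $V_k$ has a singular flight when $m<k<N$. So $V_{k+1}=\T V_k$ for these $k$. Use (1) for the first step and, if $m<N$, for the step from $m$ to $m+1$. With (2), we get $L_N\ge c\Lambda^NN^{-1-4/\eta}\delta$, which proves the claim.

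By \eqref{loss}, $\EE(\delta/\bar L_N)^{\eta/2}\le C^N$. Put $q=\eta/(4N)$. Jensen's inequality gives $\EE(\delta/\bar L_N)^{2q}\le C$. By the Cauchy--Schwarz inequality,
\[
\EE(\delta/L_N)^q\le\Lambda^{-\eta/8}+O(N^{-1/2})<1
\]
for large $N$, uniformly over the standard pairs shorter than some $\delta_1$. For an arbitrary pair, \eqref{loss} gives $\EE L_1^{-q}\ll|W|^{-q}$. Both assertions follow by iterating these two bounds.
\end{proof}

Conditionally on $V_n$, the events $d_n<\eps$ and $\chi(x_n)<\eps$ have probability $O((\eps/L_n)^q)$. Hence Proposition~\ref{growth} and \eqref{size} give
\begin{equation}\label{stable}
\PP(d_n<\eps)\ll\eps^q(\vartheta^n|W|^{-q}+1),\qquad
\PP(d^s<c\eps)\le\PP\Big(\inf_j\Lambda^j\chi(x_j)<\eps\Big)\ll(\eps/|W|)^q .
\end{equation}
From these bounds we deduce the next lemma in Appendix~\ref{A3}. After that, $k_0$ is fixed.

\begin{lemma}\label{wm}
The maps $T$ and $\T$ are weakly mixing.
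\end{lemma}

\subsection{Regeneration}

We treat both maps together. Let $(\cT,h)$ be $(T,R)$ or $(\T,1)$, and put $h_k=\sum_{i<k}h(x_i)$, so that $\cT^{h_k}x=x_k$.

\medskip\noindent\textbf{The magnet.} Let $G$ be the set of $x\in\Hs_0$ with $d^s(x)>\eps_0$ and $\Lambda^j\chi(x_{-j})>\eps_0$ for all $j\ge1$. By \eqref{stable} and its time reversal, $\mu(G)>0$ for small $\eps_0$. By Lusin's theorem, we may shrink $G$ so that the stable H-manifolds depend continuously on $x\in G$. Fix $z\in G$ in the support of $\mu|_G$.

Let $U$ be a square centred at $z$, of side much smaller than $\eps_0$. A \emph{leaf} is the intersection of a maximal stable H-manifold with $U$. Let $W^+$ and $W^-$ be very short unstable segments that cross the leaf of $z$, near the centre of $U$ and on opposite sides of $z$. The \emph{magnet} $\Gamma$ is the union of the leaves that meet both segments. It has positive measure. An H-curve \emph{crosses} $\Gamma$ if it meets every leaf of $\Gamma$ in the middle half of $U$. By transversality there is a ball $U_0$ around $z$ with the following property: an H-curve crosses $\Gamma$ if it contains a point of $U_0$ at distance at least $c\eps_0$ from its endpoints. Here $c$ is the constant in \eqref{size}.

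Let $\pi:\Gamma\to W^+$ be the projection along leaves, and let $\nu$ be normalized arclength on $W^+\cap\Gamma$. The function $1/\cos\varphi$ is $\mu$-integrable, and so is $R^\beta$ for $\beta<2$, by \eqref{tail}. By invariance and Fubini's theorem, we may translate $W^+$ slightly so that
\begin{equation}\label{generic}
\int_{W^+}(R\circ\T^n)^\beta+\int_{W^+}\frac1{\cos\varphi\circ T^n}\ll_\beta(1+n)^2\qquad(n\ge0,\ \beta<2).
\end{equation}

\begin{lemma}\label{gaps}
Let $W$ cross $\Gamma$, and let $\zeta(x)$ be the first $n$ for which the $n$-cell of $x$ misses $\Gamma$. Then $|\{x\in W\setminus\Gamma:\zeta>n\}|\ll\vartheta^n$, uniformly in $W$.
\end{lemma}

\begin{proof}
Let $x$ share its $2m$-cell with a point $y\in\Gamma$, and let $y^\pm\in W^\pm$ lie on the leaf of $y$. Let $V^\pm$ be the images under $\T^m$ of the $m$-cells of $y^\pm$ in $W^\pm$. By Lemma~\ref{cont} in the Appendix, $V^\pm$ depend only on the $m$-cell of $x$. The points $x_m,y_m,y^\pm_m$ are within $O(\Lambda^{-m})$ of each other.

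By Proposition~\ref{growth} and \eqref{stable}, outside a set of measure $O(\Lambda^{-qm/2})$, both $d^s(x_m)$ and the distance from $x_m$ to the four endpoints of $V^\pm$ exceed $\Lambda^{-m/2}$. For large $m$, the stable H-manifold of $x_m$ then meets $V^+$ and $V^-$. By the time reversal of Lemma~\ref{cont}, the arcs joining $x_m$ to these curves lie in $\T^m\mathcal D_m$. So the leaf of $x$ meets $W^+$ and $W^-$, and $x\in\Gamma$.
\end{proof}

\begin{lemma}\label{cross}
There are $k_1$ and $c_1>0$ such that every standard pair with $|W|\ge\delta_1$ has a $k$-cell and a $k'$-cell, with $k,k'\le k_1$, with the following properties. Each has probability at least $c_1$. Their images under $\T^k$ and $\T^{k'}$ cross $\Gamma$. The value of $h_{k'}$ on the second exceeds the value of $h_k$ on the first by one.
\end{lemma}

\begin{proof}
Fix $W$. Let $O$ be the open set of $y\in U_0$ with $\Lambda^j\chi(y_{-j})>\eps_0$ for $1\le j\le J$. Its measure is at least $4p:=\mu(U_0\cap G)>0$, for every $J$. By \eqref{stable} and (H3), $\PP$ can be approximated by projections of absolutely continuous measures along stable H-manifolds. So weak mixing gives $\PP(\cT^mx\in O)\ge3p$ for a set of $m$ of density one.

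Call $m$ \emph{bad} for $x$ if $m=h_k$ for some $k$ with $k<J$ or $d_{k-J}<\eps_0\Lambda^{-J}$. By \eqref{stable}, the expected number of bad $m\le n$ is at most $C_{W,J}+Cn\Lambda^{-qJ}$. For large $J$, therefore, $\PP(m\text{ is bad})\le p$ for a set of $m$ of lower density at least $0.9$. If $\cT^mx=x_k\in O$ and $m$ is not bad, then $d_k\ge c\eps_0$ by \eqref{size}, so $V_k$ crosses $\Gamma$. This happens with positive probability for two consecutive values of $m$.

The crossings persist under small perturbations of $W$, and the curves of length at least $\delta_1$ form a compact set. This gives uniform constants.
\end{proof}

\begin{proposition}\label{regen}
For every standard pair there is a random time $\sigma$, defined on an extension of $(W,\PP)$, with the following properties.
\begin{itemize}
\item[(a)] $x_\sigma\in\Gamma$, and $\pi x_\sigma$ has law $\nu$ and is independent of $(\sigma,h_\sigma)$.
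\item[(b)] $\PP(\sigma>n)\ll\vartheta^n|W|^{-q}$.
\item[(c)] $h_\sigma$ is the sum of a fair $\{0,1\}$-valued variable and an independent nonnegative integer variable.
\end{itemize}
\end{proposition}

\begin{proof}
We proceed in rounds. A round starts as soon as the current curve has length at least $\delta_1$. Toss a fair coin to choose one of the two cells of Lemma~\ref{cross}, and iterate $k$ or $k'$ times accordingly. The round fails if the point is not in the chosen cell.

Otherwise the point $y$ is distributed as a standard pair on a curve $V$ that crosses $\Gamma$. Let $\psi$ be the density, with respect to this pair, of the lift of $\nu$ to $V$. It is bounded, by (H2) and (H3). Draw $\xi$ uniformly from $[0,1]$, and declare success if $\xi<c'\psi(y)$. Here $c'$ is chosen so that, for either value of the coin, the round succeeds with the same small fixed probability $c_0$. In case of success, $\sigma$ is the current time. Properties (a) and (c) hold by construction.

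Let $\psi_n$ be the supremum of $\psi$ over the $n$-cell of $y$ in $V$. Then $\psi_n$ decreases, and $\int(\psi_n-\psi)\ll\vartheta^n$ by (H2), (H3) and Lemma~\ref{gaps}. If there is no success, iterate until the first $n$ with $\xi>c'\psi_n(y)$, and end the round there. The probability that this takes more than $n$ steps is $O(\vartheta^n)$. This stopping rule depends only on $\xi$ and on the $n$-cell. So, given the history, the point is again distributed as the standard pair on its current curve.

By Proposition~\ref{growth}, with probability $1-O(\vartheta^n)$ the curve is longer than $\delta_1$ at some time between $n$ and $2n$ steps after the attempt. Hence the time from the start of a failed round to the start of the next has a uniformly exponential tail. The number of rounds is geometric. The wait for the first round is bounded by Proposition~\ref{growth}, and (b) follows.
\end{proof}

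Fix a H\"older observable $g$ with exponent $\gamma\le1$, and put $a_n=\int g\circ\cT^n\,d\nu$. Two points of a leaf have the same return times. After $k$ iterates of $T$ their rays are $O(\Lambda^{-\cN(k)})$ apart. On a flat side, the distance between the collision points is larger by a factor at most $1/\cos\varphi$. So Proposition~\ref{regen}(a) gives
\begin{equation}\label{renew}
\EE[g\circ\cT^n;\ h_\sigma=k]=\PP(h_\sigma=k)\,(a_{n-k}+O(e_{n-k}))\qquad(k\le n),
\end{equation}
where $e_k=\Lambda^{-\gamma k}$ for $\T$, and $e_k=\int\min\{1,\Lambda^{-\cN(k)}/\cos\varphi\circ T^k\}^\gamma d\nu$ for $T$. Split this integral according to whether $\cN(k)\le\log^2k$, and use \eqref{generic}. This gives $e_k\ll(1+k)^{-\beta}$ for every $\beta<2$. If $h$ is bounded, then $e_k\ll\vartheta^k$.

\begin{proposition}\label{incr}
For every $\beta<2$ we have $|a_{n+1}-a_n|\ll n^{-\beta}$. If $h$ is bounded, then $|a_{n+1}-a_n|\ll\vartheta^n$.
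\end{proposition}

\begin{proof}
The measure $\nu$ is not a standard pair, but it is a difference of two combinations of them. Indeed, for a large integer $J$, almost everywhere on $W^+$,
\[
1_\Gamma=1_{\{\zeta>J\}}-1_{\{J<\zeta<\infty\}} .
\]
Apply Proposition~\ref{regen} from time $J$ on the first set, and from time $\zeta$ on the second. Let $\sigma$ be the total number of steps. By Lemma~\ref{gaps} and Proposition~\ref{growth}, the second set has length $O(\vartheta^J)$, and on both sets $\{\sigma>J+n\}$ has length $O(\vartheta^n)$.

Let $(p_j)$ be the resulting signed law of $h_\sigma$, normalized by $|W^+\cap\Gamma|$. Then $\sum p_j=1$ and $\sum|p_j|\le1+C\vartheta^J$. By \eqref{generic} and H\"older's inequality, $h_\sigma$ has moments of every order $\beta<2$ on both sets, and these are $O(J^C)$. In particular, the negative part of $\sum jp_j$ tends to $0$ as $J\to\infty$. Put $\bar p_j=\sum_{i>j}p_i$. By \eqref{renew},
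\[
a_n=\sum_{j\le n}p_ja_{n-j}+b_n,\qquad |b_n|+|\bar p_n|\ll n^{-\beta}.
\]
For the generating functions this reads $(1-z)a(z)\bar p(z)=b(z)$, because $1-p(z)=(1-z)\bar p(z)$.

We claim that $\bar p(z)\neq0$ for $|z|\le1$ when $J$ is large. By Proposition~\ref{regen}(c), $|p(z)|\le\frac12|1+z|(1+C\vartheta^J)$. So $p(z)=1$ forces $|1-z|\ll\vartheta^{J/2}$. For such $z$,
\[
|\bar p(z)-\bar p(1)|\ll|1-z|^{1/2}\sum_jj^{3/2}|p_j|\ll\vartheta^{J/4}J^C,
\]
whereas $\bar p(1)=\sum jp_j\ge1$. This proves the claim.

For $\beta>1$, Wiener's lemma says that if a power series has coefficients $O(n^{-\beta})$ and no zero in the closed unit disc, then its reciprocal has coefficients $O(n^{-\beta})$ \cite[Appendix A]{Go}. Hence $(1-z)a(z)=b(z)/\bar p(z)$ has coefficients $O(n^{-\beta})$. If $h$ is bounded, then $b$ and $\bar p$ are analytic in a larger disc, and the coefficients decay exponentially.
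\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{sharp}}

Put $m=\lceil\log^2n\rceil$. Regeneration will take fewer than $m$ flights, so we must bound the measure of the orbits with at most $m$ flights up to time $n$. A union bound over these flights loses a power of $m$. The next lemma avoids this loss.

\begin{lemma}\label{cluster}
Under the assumptions of Theorem~\ref{sharp}, $\mu(\cN(n)\le m)\ll\omega(n)$.
\end{lemma}

\begin{proof}
Let $\tau_j=\tau\circ\T^j$ and $Z=\sum_{|j|\le m}\min\{\tau_j,\tau_0\}$. Since $R\asymp\tau$,
\[
\mu(\cN(n)\le m)\ll\int_{\M}\tau_0\,1_{\{\tau_0+\dots+\tau_m>cn\}}\,d\mu\le\int_{\M}Z\,1_{\{Z>cn\}}\,d\mu .
\]
For the second inequality, split according to the index $j$ of the longest flight, and change variables by $\T^j$.

Let $A_t=\{t\le\tau_0<2t\}$, with $t$ large and dyadic. This set is covered by boundedly many strips of width $O(1/t)$ in each direction of $\Theta_t$. The ends of these strips are unstable curves, with the measure $\cos\varphi\,dr$. Cut them by $\partial\Hs$, and let $L$ be the length of the resulting H-curves. In each strip, $\{L<\eps\}$ has width $O(\min\{\eps,1/t\})$. So we get a family of standard pairs with total mass $O(\omega(t)/t)$ and with $\int L^{-q}\ll t^{q-1}\omega(t)$. Propositions~\ref{growth} and \ref{onestep}(a) give
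\[
\mu(A_t\cap\{\tau_j>s\})\ll\frac{\omega(t)}t\,(\vartheta^{|j|}t^q+1)\,s^{-q}
\]
for $j\ge1$. The same bound holds for $j\le-1$ by time reversal.

If $\tau_j\le t/j^2$ for all $K<|j|\le m$, then $Z\le(4K+6)t$ on $A_t$. Summing the last bound over these $j$, we get
\[
\mu(A_t\cap\{Z>(4K+6)t\})\ll\frac{\omega(t)}t\,(\vartheta^K+m^2t^{-q}).
\]
Also $Z\le(4m+2)t$ on $A_t$. Hence $\int_{A_t}Z1_{\{Z>cn\}}\,d\mu\ll\omega(t)(\vartheta^{n/t}+m^3t^{-q})$, and the integral vanishes unless $t\gg n/m$. Since $\omega$ is regularly varying with negative index, the sum over dyadic $t$ is $O(\omega(n))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Fix $n$ and put $\eps_n=\exp(-\log^{3/2}n)$. A quantity is \emph{negligible} if it is $O(n^{-K})$ for every $K$. Let $j(x)\ge0$ be the first time at which $T^jx\in\M$.

In a fixed direction, the set $\{j\le n\}$ consists of $O(n)$ arcs, namely the ends of the strips and their crossings with the sides. Discard the points that arrive in $\M$ with $\cos\varphi<\eps_n$. Cut the rest at the preimages of $\partial\Hs$, and into arcs of length at most $\eps_n$. This leaves $O(n/\eps_n)$ arcs in each direction. Discard those whose image under $T^j$ is shorter than $\eps_n^2$. The discarded set has negligible measure.

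Each remaining arc, with the conditional measure of $\mu$, is mapped by $T^j$ to a standard pair. Apply Proposition~\ref{regen} to it and put $\Phi=j+h_\sigma$. Put $\Phi=\infty$ on the rest of $M$. We write $\PP$ for the resulting extension of $\mu$, and set $s_n=\PP(\Phi>n)$. Clearly $s_n\ge S(n)$.

The event $\sigma\ge m$ is negligible. So, outside a negligible event, $\Phi\ge k$ implies $\cN(k)\le m$ for all $k\le n$. By Lemma~\ref{cluster} and Proposition~\ref{flat}(b), $s_n\ll\omega(n)$. Taking $\omega(t)=t^{-1+\eps}$ also gives $s_n\ll n^{-1+\eps}$. By invariance and \eqref{tail},
\begin{equation}\label{ends}
\mu(x\in\M,\ \cN(k)\le m)+\mu(T^kx\in\M,\ \cN(k)\le m)\ll m^3(1+k)^{-\beta}.
\end{equation}
Since $T^\Phi x\in\M$, this gives $\PP(\Phi=k)\ll m^3(1+k)^{-\beta}$ for $k\le n$.

By Proposition~\ref{incr}, $|a_{n-k}-a_n|$ is $O(kn^{-\beta})$ for $k\le n/2$, and $O((1+n-k)^{1-\beta})$ for $k\le n$. Therefore
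\[
\sum_{k\le n}\PP(\Phi=k)\,(|a_{n-k}-a_n|+e_{n-k})\ll m^3n^{2-2\beta}\ll n^{-2+\eps}
\]
for $\beta$ close to $2$. The function $f$ is constant on each arc, up to a negligible error. So \eqref{renew} gives
\[
\int f\cdot g\circ T^n\,d\mu=a_n\,\mu(f)+\EE[f\,(g\circ T^n-a_n);\ \Phi>n]+O(n^{-2+\eps}).
\]
For $f=1$ the left side is $\mu(g)$. Hence $a_n-\mu(g)\ll n^{-1+\eps}$. Multiply the identity for $f=1$ by $\mu(f)$, subtract it from the general one, and replace $a_n$ by $\mu(g)$. After renaming $\eps$, we obtain
\[
C_n(f,g)=\EE\big[(f-\mu(f))\,(g\circ T^n-\mu(g));\ \Phi>n\big]+O(n^{-2+\eps}).
\]
The expectation is $O(s_n)$, which proves (a). If $f$ and $g$ are supported in $\M$, then by \eqref{ends} the terms containing $f$ or $g\circ T^n$ contribute $O(n^{-2+\eps})$. The remaining term is $s_n\mu(f)\mu(g)$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For (c), apply Theorem~\ref{sharp} with $\omega(t)=t^{-1+\eps}$, and use Proposition~\ref{flat}(b) and (d).

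In (a) and (b), both $h$ and the hitting time $j$ are bounded; for $\T$ we have $j=0$ and we normalize $\mu$ on $\M$. Repeat the construction above with $\eps_n=e^{-cn}$ and $c$ small. Then $\PP(\Phi>n/2)\ll\vartheta^n$. By Proposition~\ref{incr}, $a_n$ converges exponentially fast to a limit $a_\infty$. So \eqref{renew} gives $\int f\cdot g\circ\cT^n\,d\mu=a_\infty\mu(f)+O(\vartheta^n)$. The choice $f=1$ shows that $a_\infty=\mu(g)$.
\end{proof}

\section{Corollaries and examples}\label{examples}

Theorem~\ref{sharp} identifies the exact order whenever $S(n)$ and $|\Theta_n|$ are comparable to the same regularly varying function. By Proposition~\ref{flat}(b) and (c), the order known for rectangles extends as follows.

\begin{corollary}
Suppose that the horizon is infinite and the corridors are isolated. Then $|C_n(f,g)|\ll1/n$ for all H\"older $f,g$. If $f,g$ are supported in $\M$ and $\mu(f)\mu(g)>0$, then $C_n(f,g)\asymp1/n$ for large $n$.
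\end{corollary}

The assumption on the corridors cannot be dropped.

\begin{example}\textbf{An L-shaped table.}
Let $P=([0,2]\times[0,1])\cup([0,1]\times[0,2])$, with coordinates $(x,y)$. The only scatterer is the disc of radius $0.49$ centred at $(1/2,3/2)$. We show that $|\Theta_t|\ll(\log t)/t$ and $S(n)\gg(\log n)/n$. It follows that
\[
|C_n(f,g)|\ll\frac{\log n}n
\]
for all H\"older $f,g$, and that this is the exact order when $f,g$ are supported in $\M$ and $\mu(f)\mu(g)\neq0$.

Parametrize a direction by the horizontal advance $w$ during a vertical travel of length $2$. Then $|d\theta|\asymp dw/(1+w^2)$. Unfold the lower rectangle horizontally to $\mathbb R/4\mathbb Z$. Consecutive arrivals at the line $y=1$ differ by $w$, and the particle is reflected there if it arrives in $(1,3)$.

\emph{Lower bound.} Let $1\le k\le t$ and $|w-4k|<ck/t$. An orbit that first arrives in $(3/2,5/2)$ stays in the lower rectangle for time $t$. Such orbits fill a fixed proportion of the area, and these directions have measure $\asymp1/(kt)$. Summing over $k$ gives $S(n)\gg(\log n)/n$.

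\emph{Upper bound.} Suppose first that a free segment crosses the upper square, reaches the top side and crosses back. To pass the disc it must have $|w|<1/2$. Both crossings of $y=3/2$ are within $0.01$ of a wall, so $|w|\le0.04$. Within horizontal travel $4$, such an orbit sweeps through $1/4<x<3/4$ and hits the disc. Hence $|w|\ll1/t$.

Any other free segment lies in the lower rectangle, except for end pieces of bounded vertical travel. If $|w|<ct$, it has $N\gg t/(1+|w|)$ consecutive arrivals in $(1,3)$. This forces $\operatorname{dist}(w,4\mathbb Z)\le2/(N-1)$. In all cases, either $|w|\ge ct$ or $\operatorname{dist}(w,4\mathbb Z)\ll(1+|w|)/t$. These directions have measure $O((\log t)/t)$.
\end{example}

For a general table we have not determined the factor $n^{o(1)}$ in Theorem~\ref{main}(c). Our results also do not cover the billiard flow or irrational polygons.

\appendix
\section{Appendix}

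\subsection{Proof of Lemma \ref{outer}}\label{A1}

Let $z\in\M$ be non-grazing. Divide the points $y\ne z$ near $z$ into $Q^+(z)$, where $\Delta r\,\Delta\varphi\ge0$, and $Q^-(z)$, where $\Delta r\,\Delta\varphi<0$. Choose a side of the ray of $z$. There are finitely many strips in this direction, so the nearby parallel flights on this side belong to one strip. They fill an open \emph{half-strip} $\Pi$ that is free of obstacles. It ends on a scatterer $B'$, which the limiting ray meets at a point $z'$, possibly tangentially. We need two observations.

(i) If $y\in Q^+(z)$ is close enough to $z$, its flight is regular and runs in one of the two half-strips. Indeed, its ray moves away from that of $z$ at a small angle, so it stays in a half-strip until it meets $B'$. It then enters the interior of $B'$. When $z'$ is a tangency, this is because the ray crosses the inner normal of $B'$ at $z'$.

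(ii) Suppose that $z'$ is non-grazing. Develop $\Pi$ in the plane, and let $\mathcal G$ be the local diffeomorphism near $z$ given by flying to $B'$ and ignoring the other obstacles. If $y$ is close to $z$, and both $y$ and $\mathcal Gy$ are based strictly on the side of $\Pi$, then the flight of $y$ lies in $\Pi$. So it is regular, and $\T y=\mathcal Gy$.

Suppose that the lemma fails for curves $W^n$ with $|W^n|\to0$ and points $x^n\in W^n$. Passing to a subsequence, we may assume that $k$ is fixed and that $x^n_i\to z_i$ for $0\le i\le k$. All the $z_i$ are non-grazing. If $x^n_k=z_k$ for infinitely many $n$, then the first $k$ flights of $z_0$ are regular. This is an open condition, so we have a contradiction. Since the flight of $x_k^n$ is singular, (i) lets us assume that all $x^n_k$ lie in one component of $Q^-(z_k)$.

By the time reversal of (i), the flight arriving at $x^n_k$ runs in a half-strip $\Pi_{k-1}$ from $z_{k-1}$ to $z_k$. The corresponding map $\mathcal G^{-1}$ takes decreasing curves to decreasing curves, so $x^n_{k-1}\in Q^-(z_{k-1})$. Repeating this, we find half-strips $\Pi_i$ from $z_i$ to $z_{i+1}$ that contain the flights of $x^n$, for all $i<k$. Moreover, $r(x^n_i)\ne r(z_i)$ for all $i$. Let $\epsilon_i$ be the sign of $r(x^n_i)-r(z_i)$. The side of $\Pi_i$ is described by $\epsilon_i$ at its start and by $\epsilon_{i+1}$ at its end.

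Now iterate $W^n$ by the local maps $\mathcal G$. The beams diverge, so their rays keep their lateral order. Move along $W^n$ from $x^n$ in the direction that increases $\epsilon_0r$. Then $\epsilon_ir$ increases along the $i$-th image, for every $i\le k$. By (ii), for large $n$ the first $k$ flights stay regular up to the endpoint of $W^n$. This is a contradiction. \qed

\subsection{Continuation of cells}

The next lemma is our version of the continuation property of singularity curves \cite[Chapter~4]{CM}.

\begin{lemma}\label{cont}
Let $W$ be an increasing curve. Suppose that its endpoints are joined by a path in $\mathcal D_n$ that is homotopic to $W$ in $\M$. Then $W\subset\mathcal D_n$.
\end{lemma}

\begin{proof}
Lift the flights of the path continuously to the universal cover of $X$. They all join the same two scatterers. The flights of the two endpoints diverge, so they do not meet. Together with an arc of each scatterer, they form a simple closed curve. The path of flights contracts this curve without crossing any obstacle, so the disc that it bounds contains no obstacle.

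The ray of an interior point of $W$ enters this disc and diverges from both extreme flights. So it leaves the disc through the arc of the target, and its flight is regular. The curves $W$ and $\T W$ are increasing, and each has its endpoints in one homogeneity strip, so they miss $\partial\Hs$. Finally, $\T W$ is homotopic to the image of the path. The lemma follows by induction on $n$.
\end{proof}

\subsection{Proof of Lemma \ref{wm}}\label{A3}

We use Hopf's method. Let $e$ be a measurable function on $\M$ that, off a null set, is constant along stable and along unstable H-manifolds. We first show that $e$ is almost everywhere constant on each component of $\Hs_0$.

Let $z\in\Hs_0$ have a regular past, meaning that $z\in\T^n\mathcal D_n$ for all $n$. Fix a small $\eps>0$. For a large $n$, the map $\T^{-n}$ is smooth near $z$. By (H1), the unstable manifolds in a small neighbourhood of $z$ make an angle below $\eps$ with a fixed unstable direction. Consider a small parallelogram in this neighbourhood, with sides of length $\delta$ in that direction and $\eps\delta$ in a stable direction.

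Apply \eqref{stable} to the segments parallel to the long side. For small $\eps$, it shows that $99\%$ of the points have $d^s>C\eps\delta$. The segments parallel to the short side are expanded by $\T^{-n}$ to length at least $c\Lambda^n\eps\delta$. Apply the time reversal of \eqref{stable} to these images, and map forward again. For large $n$, it shows that $99\%$ of the points have $d^u>C\delta$. Each of these stable manifolds meets each of these unstable manifolds. By absolute continuity, $e$ is constant on $98\%$ of the parallelogram.

Suppose that $e$ is not almost everywhere constant near $z$. Then some set $\{e\in B\}$ and its complement both have density points there. By continuity, some translate of a small parallelogram has exactly half of its area in $\{e\in B\}$. This is a contradiction.

The same argument applies if $z$ has a regular future. The remaining points of $\Hs_0$ lie both on one of countably many strictly increasing curves and on one of countably many strictly decreasing curves. So they form a countable set, which does not disconnect any component of $\Hs_0$. This proves the claim.

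Now let $\cT$ be $T$ or $\T$, and let $|\lambda|=1$. Take a continuous $g$ that vanishes off $\M$. The forward and backward ergodic averages of $\lambda^{-k}g\circ\cT^k$ converge almost everywhere to the projection of $g$ on the $\lambda$-eigenspace. On $\M$, the forward limit is constant along stable H-manifolds, and the backward limit along unstable ones. Almost every orbit meets $\M$, so these projections are dense in the eigenspace. Since $k_0$ can be arbitrarily large, every eigenfunction $e$ is almost everywhere constant on each component of $\M$.

A minimal direction shows that any two scatterers are connected by a chain of regular flights. So if $e\neq0$, then all these constants are nonzero. Choose a line tangent to a scatterer that reaches scatterers transversally in both directions and has no other singularity. Such a line exists in all but countably many directions. The nearby trajectories join the same two scatterers, and those that touch the middle scatterer make exactly one more collision than those that miss it. Hence $\lambda=1$, and $e$ is constant. \qed

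\end{document}
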